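# Hard edge universality for biorthogonal ensembles with arbitrary weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borodin computed the scaling limit at the origin of the biorthogonal Jacobi, Laguerre and Hermite ensembles. For every $\theta>0$ we determine all measures $\mu$ on $(0,\infty)$ that produce his hard edge limit: $\mu(0,s]$ must vary regularly at $0$, and the Christoffel–Darboux kernel at the origin must tend to infinity. The measure may be singular, and its support away from the origin is unrestricted.

For varying weights $x^\alpha e^{-NV(x)}$ we prove universality, with the exact scale, for continuous potentials satisfying a Hölder condition at the single point $0$. Neither analyticity nor a one-cut condition is needed. Even weights on the real line are also treated.

## 1. Introduction

Fix $\theta>0$. By a *weight* we mean a Borel measure $\mu$ on $(0,\infty)$ with infinite support and finite moments. The biorthogonal, or Muttalib–Borodin, ensemble $X^N(\mu)$ is the random configuration $x_1<\dots<x_N$ with law
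$$
Z_N^{-1}D_N(X)\prod_j\mu(dx_j),\qquad D_N(X)=\prod_{i<j}(x_j-x_i)(x_j^\theta-x_i^\theta).
$$
Its correlation functions with respect to $\mu$ are $\det[K_N(x_i,x_j)]$. Here $K_N(x,y)=\sum_{k,l=0}^{N-1}c_{kl}x^ky^{\theta l}$, and $(c_{kl})$ is the inverse of the matrix $g_{lk}=\int x^{\theta l+k}d\mu$.

Throughout, $\alpha>-1$ and
$$
a=\alpha+1,\qquad \rho=\frac{\theta}{1+\theta},\qquad m=\min(1,\theta),
$$
so that $\rho<m$. For the weights $x^\alpha$ on $(0,1)$ and $x^\alpha e^{-x}$, Borodin [B] found the limit kernel
$$
\mathcal K^{(\alpha,\theta)}(x,y)=\sum_{k,l\ge0}\frac{(-x)^k}{k!\,\Gamma(\frac{a+k}\theta)}\,\frac{(-y^\theta)^l}{l!\,\Gamma(a+\theta l)}\,\frac{\theta}{a+k+\theta l}.
$$
Let $\mathcal B^{(\alpha,\theta)}$ be the determinantal process with this kernel relative to $x^\alpha dx$. We often omit the superscripts.

Forrester and Wang [FW] treated the general Jacobi weight, and further solvable ensembles appear in [CZ]. Universality for $x^\alpha e^{-NV(x)}$ was proved for $\theta=\frac12$ in [KM], for $1/\theta\in\mathbb N$ in [M], for $\theta\in\mathbb N$ in [WZ], and for all $\theta$ by Wang [W]. These four papers use Riemann–Hilbert problems and require $V$ to be real analytic and one-cut regular.

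Much more is known for $\theta=1$. Following Lubinsky [L], Eichinger, Lukić and Woracek [ELW] showed that regular variation of the measure characterizes the Bessel kernel limit. Those proofs use positive definiteness of the kernel, which is lost when $\theta\ne1$.

Our main result, Theorem 5.2, gives a characterization for every $\theta$:

*There are $s_N\to0$ with $X^N(\mu)/s_N\to\mathcal B^{(\alpha,\theta)}$ if and only if $\mu(0,s]$ is regularly varying at $0$ with index $\alpha+1$ and $K_N(0,0)\to\infty$. In that case*
$$
(\alpha+1)\,\mu(0,s_N]\,K_N(s_Nx,s_Ny)\to\mathcal K^{(\alpha,\theta)}(x,y).
$$

The second condition follows from the first whenever $\int e^{\varepsilon x^\rho}d\mu<\infty$ for some $\varepsilon>0$.

For the weights $x^\alpha e^{-NV(x)}$ we assume only that $V$ is continuous, $V(x)/\log x\to\infty$ at infinity, and $V(x)-V(0)=O(x^\kappa)$ at $0$ for some $\kappa>\rho$. We prove that $c=\lim_{x\to0}x^{-\rho}\sigma[0,x]$ exists for the equilibrium measure $\sigma$. If $c>0$, the limit is $\mathcal K$ on the scale
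$$
\Bigl(\frac{\ell_\theta}{cN}\Bigr)^{1+1/\theta},\qquad \ell_\theta=\frac{1+\theta}{\pi}\,\theta^{-\rho}\sin\pi\rho .\tag{1.1}
$$
Unlike [W], we obtain no error terms and no asymptotics of individual biorthogonal polynomials.

The proof shows that every nonempty limit of the ensembles is a Gibbs process with $\sim\ell r^\rho$ points in $(0,r]$. A monotonicity argument shows that $\ell$ determines the process, and Borodin's Jacobi computation identifies it.

The idea of deriving universality from uniqueness of Gibbs measures appears in [BEY]; see [DHLM], [A] for the $\mathrm{Sine}_\beta$ process. For $\theta=1$, our uniqueness statement is close to the theorem of Molag and Stevens [MS] on conditional measures of the Bessel process. The weighted integral in Section 3 is modelled on the classical proofs of the $\cos\pi\rho$ theorem for entire functions.

Section 2 collects facts about finite ensembles, and Section 3 contains the a priori estimates. Section 4 proves a general limit theorem. Sections 5, 6 and 7 apply it to fixed, varying and Hermite type weights. Section 8 is an appendix with a lemma needed for the necessity part.

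## 2. Generalities

Let $\mathfrak X$ be the set of nondecreasing sequences $X=(x_j)$ in $(0,\infty]$ with $T(X)=\sum x_j^{-m}<\infty$. Infinite entries stand for absent points. With the metric $\sum|x_j^{-m}-y_j^{-m}|$ this is a Polish space.

We write $n_X(r)$ for the number of points in $(0,r]$, $X\setminus j$ for $X$ without $x_j$, and $X_{>k}=(x_j)_{j>k}$. Put
$$
\Pi_X(z,w)=\prod_j\Bigl(1-\frac z{x_j}\Bigr)\Bigl(1-\frac w{x_j^\theta}\Bigr),\qquad W_X(x)=\Pi_X(x,x^\theta)\ge0,
$$
$$
W_X^+=W_X\mathbf 1_{[0,x_1)},\qquad I(X)=\int W_X^+\,d\mu .
$$
The functions $\Pi_X$ and $W_X^+$ depend continuously on $X$, locally uniformly in their arguments. Also, $W_X^+(x)$ decreases in $x$ and increases in each $x_j$.

On configurations $Y$ of $N-1$ points consider the measure
$$
\pi(dY)=Z_N^{-1}D_{N-1}(Y)\prod_j y_j^{1+\theta}\mu(dy_j).
$$
Set $y_0=0$ and $y_N=\infty$. For $X=X^N(\mu)$ and $\varphi\ge0$, the definition of the ensemble gives
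$$
\mathbb E\,\varphi(x_j,X\setminus j)=\int\pi(dY)\int_{y_{j-1}}^{y_j}\varphi(x,Y)W_Y(x)\,\mu(dx).\tag{2.1}
$$
In particular $I_j(Y)=\int_{y_{j-1}}^{y_j}W_Y\,d\mu$ satisfies $\int I_j\,d\pi=1$, and $X\setminus1$ has law $I\pi$.

Write $K_N(x,y)=K_N[x,y^\theta]$. Then
$$
K_N[z,w]=\int\Pi_Y(z,w)\,\pi(dY).\tag{2.2}
$$
To see this, expand the Vandermonde determinants of $(z,Y)$ and $(w,Y^\theta)$ in $z$ and $w$. By Andréief's identity, the coefficients on the right are the cofactors of $(g_{lk})$ divided by $\det(g_{lk})=Z_N$. Convergence of kernels will mean locally uniform convergence in $(z,w)\in\mathbb C^2$.

From (2.1) and (2.2),
$$
\mathbb P(x_1\le t)\le\mu(0,t]\,K_N(0,0).\tag{2.3}
$$

Given $X_{>k}=P$, the first $k$ points form the $k$-point ensemble of the measure $W_P^+\mu$. Denote its law by $\gamma_k^\mu(P)$. The symbol $\preceq$ denotes stochastic domination for the coordinatewise order.

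**Proposition 2.1.** *Let $X=X^N(\mu)$.*

(a) *If $P\le P'$, then $\gamma_k^\mu(P)\preceq\gamma_k^\mu(P')$.*

(b) *If $g>0$ is nondecreasing and $g\mu$ is a weight, then $(x_1,\dots,x_{N-1})\preceq X^{N-1}(g\mu)$.*

(c) *If $0\le p\le1+\theta$, then $X^{N-1}(x^p\mu)\preceq(x_2,\dots,x_N)$.*

*Proof.* We use the Holley–Preston inequality [P], [KR]. It says that if probability densities $p_1,p_2$ with respect to a product measure satisfy $p_1(x)p_2(y)\le p_1(x\wedge y)p_2(x\vee y)$, then $p_1\preceq p_2$.

For $x\le x'<y\le y'$ we have
$$
(y-x)(y'-x')-(y'-x)(y-x')=(y'-y)(x'-x)\ge0 .
$$
Hence $D=\prod_{i<j}(x_j-x_i)_+(x_j^\theta-x_i^\theta)_+$ satisfies $D(x)D(y)\le D(x\wedge y)D(x\vee y)$. It follows that $X^k(f\mu)\preceq X^k(g\mu)$ whenever $f(x)g(y)\le f(y)g(x)$ for all $y<x$.

For (a), take $f=W_P^+$ and $g=W_{P'}^+$, and check this condition factor by factor. For (b), condition on $x_N$, which produces a nonincreasing $f$. For (c), condition on $x_1$, and take $f=x^p$ and $g=(x-x_1)_+(x^\theta-x_1^\theta)_+$. ∎

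For Hermitian kernels the next statement follows from the spectral theorem [HKPV]. Here a different argument is needed.

**Proposition 2.2.** *For $X=X^N(\mu)$, the variable $n_X(r)$ is distributed as a sum of independent Bernoulli variables. In particular, $\operatorname{Var}n_X(r)\le\mathbb E\,n_X(r)$.*

*Proof.* Let $\phi=z$ on $(0,r]$ and $\phi=1$ on $(r,\infty)$. Then
$$
\mathbb E\,z^{n_X(r)}=Z_N^{-1}\det\Bigl[\int x^{k+\theta l}\phi\,d\mu\Bigr].
$$
It suffices to show that this polynomial has no zero $z\notin(-\infty,0]$. At such a zero there is a complex polynomial $p\neq0$ of degree less than $N$ with $\int p\phi\,x^{\theta l}d\mu=0$ for all $l<N$.

For almost every $t\in[0,\pi)$, the function $h_t=\operatorname{Re}(e^{it}p\phi)$ has finitely many zeros. It must change sign at least $N$ times on $(0,\infty)$. Otherwise, multiplying it by $\pm\prod(x^\theta-u_i^\theta)$ over its sign changes $u_i$ would give a nonnegative function with finitely many zeros and zero integral.

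Write $p=p_0p_1$, where $p_0$ is monic and contains the $d_0$ real zeros, and $p_1$ contains the $d_1$ nonreal ones. With its jump at $r$ filled in, the argument of $p_1\phi$ has total variation at most $\pi d_1+|\arg z|<\pi(d_1+1)$. By Banach's indicatrix formula, for a set of $t$ of positive measure this argument meets $\frac\pi2-t+\pi\mathbb Z$ at most $d_1$ times. For such $t$, the function $h_t$ has at most $d_0+d_1<N$ sign changes, a contradiction. ∎

## 3. A priori estimates

Below, $C$ denotes positive constants independent of $N$. A sequence of nonnegative random variables $\Lambda_N$ is *tight* if $\lim_{A\to\infty}\limsup_N\mathbb P(\Lambda_N>A)=0$.

Put $L(t)=\log|1-t|+\log|1-t^\theta|$ and $U_X(x)=\log W_X(x)=\sum_jL(x/x_j)$. For $0<\operatorname{Re}s<m$, a classical integral gives
$$
\hat L(s)=\int_0^\infty L(t)\,t^{-s-1}dt=\frac\pi s\Bigl(\cot\pi s+\cot\frac{\pi s}\theta\Bigr)=\frac{\pi\sin(\pi s/\rho)}{s\,\sin\pi s\,\sin(\pi s/\theta)} .
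$$
Thus $\hat L(\rho)=0$. Since $L$ changes sign only once, from negative to positive, the continuous function
$$
\psi(t)=-t^\rho\int_0^tL(u)u^{-\rho-1}du=t^\rho\int_t^\infty L(u)u^{-\rho-1}du
$$
is positive. Its behaviour at $0$ and $\infty$ shows that $\psi(t)\asymp\log(1+t^m)$.

For a measure $\sigma$, set $\Phi_\sigma(r)=r^{-\rho}\int\psi(r/x)\,\sigma(dx)$. Regarding $X\in\mathfrak X$ as a counting measure, we have
$$
\Phi_X(r)=-\int_0^rU_X(x)\,x^{-\rho-1}dx,\qquad n_X(r)\le Cr^\rho\Phi_X(r),\qquad\Phi_X(1)\le CT(X).\tag{3.1}
$$
Let $c_\psi=\rho\int_0^\infty\psi(t)t^{-\rho-1}dt$.

**Lemma 3.1.** *Let $\sigma[0,r]\le Cr^\rho$ for all $r>0$. If $\Phi_\sigma(r)\to c_\psi\ell$ as $r\to\infty$, then $r^{-\rho}\sigma[0,r]\to\ell$. The same holds as $r\to0$.*

*Proof.* Call a continuous function $g$ admissible if $\sum_{j\in\mathbb Z}\max_{[j,j+1]}|g|<\infty$. Wiener's second Tauberian theorem [K, Ch. II] states the following. Let $\omega$ be a measure with $\sup_v\omega[v,v+1]<\infty$. If $g*\omega\to A\int g$ at $+\infty$ for one admissible $g$ with nowhere vanishing Fourier transform, then this holds for all admissible $g$.

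Take $g(u)=e^{-\rho u}\psi(e^u)$, and let $\omega$ be the image of $x^{-\rho}\sigma(dx)$ under $\log$. Then $g*\omega(u)=\Phi_\sigma(e^u)$, so $A=\rho\ell$. Moreover
$$
\int_0^\infty\psi(t)t^{-s-1}dt=\frac{\hat L(s)}{\rho-s},
$$
which has no zeros on $\operatorname{Re}s=\rho$. Now approximate $e^{-\rho u}\mathbf 1_{u\ge0}$ from above and below by admissible functions. For $r\to0$, reflect. ∎

The next two lemmas bound $U_X$ from below and from above. Put $q(t)=-L(\min(t,1/t))\ge0$ and $Q_X(x)=\sup_jq(x/x_j)$. For a function $b$, let
$$
\Lambda_b(X)=1+\sum_{x_j<\infty}\frac{e^{-b(x_j)}}{W_{X\setminus j}(x_j)} .
$$

**Lemma 3.2.** (a) *Let $b$ be a continuous concave function of $x^\kappa$, where $0<\kappa\le m$, with $b(0)=0$. If $\Lambda_b(X)<\infty$, then*
$$
U_X\ge-b-\log\Lambda_b(X)-2Q_X
$$
*on $(0,x_j]$ for every finite $x_j$. If $b$ is nondecreasing, the bound holds on $(0,\infty)$.*

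(b) *If $1+n_X(r)\le Mr$ for $r\ge1$, then $\int_r^\infty Q_X\,x^{-\rho-1}dx\le Cr^{-\rho}\log(2Mr)$ for $r\ge1$.*

(c) *For $X=X^N(\mu)$ and $\varphi\ge0$,*
$$
\mathbb E\Bigl[I(X)\sum_j\frac{\varphi(x_j)}{W_{X\setminus j}(x_j)}\Bigr]\le\int\varphi\,d\mu,\qquad I(X)\ge\tfrac12\,\mu\bigl(0,(4T(X))^{-1/m}\bigr].
$$

*Proof.* (a) The points are distinct because $\Lambda_b<\infty$. Since $\kappa\le m$, the function $L(t)$ is concave in $t^\kappa$ on $(0,1)$ and on $(1,\infty)$. Also $L(t)+q(t)=(1+\theta)\log^+t$. Hence
$$
H(x)=U_X(x)+q(x/x_j)+q(x/x_{j+1})
$$
extends to a concave function of $x^\kappa$ on $[x_j,x_{j+1}]$. For $i=j,j+1$,
$$
H(x_i)\ge\log W_{X\setminus i}(x_i)\ge-b(x_i)-\log\Lambda_b .
$$
By concavity, $H+b\ge-\log\Lambda_b$ on the whole interval.

On $[0,x_1]$, argue in the same way with $H=U_X+q(x/x_1)$, which vanishes at $0$. To the right of a last point $x_n$, the function $U_X+q(x/x_n)$ is increasing, which gives the last assertion.

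(b) The function $e^{q/4}$ is integrable near $1$ and bounded elsewhere. Therefore $\int_r^{2r}e^{Q_X/4}\frac{dx}x\le C(1+n_X(4r))$. Apply Jensen's inequality and sum over dyadic intervals.

(c) Apply (2.1) to $\varphi(x)I(Y)/W_Y(x)$, sum over $j$, and use $I(X)\le I(X\setminus j)$. The second inequality follows from $W_X^+(x)\ge1-2T(X)x^m$. ∎

For nondecreasing $b$ and $1\le r\le R$, parts (a) and (b) together with (3.1) give
$$
\Phi_X(R)-\Phi_X(r)\le\int_r^Rb(x)\,x^{-\rho-1}dx+Cr^{-\rho}\log(2M\Lambda_br).\tag{3.2}
$$

**Lemma 3.3.** *For $X=X^N(\mu)$ there is a random variable $\Lambda'\ge1$ with $\mathbb P(\Lambda'>A^2)\le3/A$ for all $A>0$, such that*
$$
\int_{(0,r]}W_{X\setminus1}\,d\mu\le\Lambda'\,(1+n_X(r))^2\,\mu\bigl(0,\min(r,x_1)\bigr]\qquad\text{for all }r>0.\tag{3.3}
$$

*Proof.* Let $Y=X\setminus1$ and $S=\sum_jj^{-2}I_j(Y)/I(Y)$. Since $Y$ has law $I\pi$, we have $\mathbb ES\le2$.

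Given $Y$, the density of $x_1$ with respect to $\mu$ is at most $1/I(Y)$. Hence $\mathbb P\bigl(\mu(0,x_1]\le I(Y)/A\bigr)\le1/A$.

Take $\Lambda'=\max\bigl(1,\,S\,I(Y)/\mu(0,x_1]\bigr)$. For $r\ge x_1$, the left side of (3.3) is at most $\sum_{j\le1+n_X(r)}I_j(Y)$, which gives the claim. For $r<x_1$, use $W_Y\le1$ on $(0,r]$. ∎

We now consider sequences of weights $\nu_N$ such that
$$
\limsup_N\int e^{-x^\kappa}d\nu_N<\infty\quad\text{for some }0<\kappa<m.\tag{3.4}
$$
We may and do assume $\kappa>\rho$. Put $M(X)=\sup_{r\ge1}(1+n_X(r))r^{-\kappa}$. Vague convergence is always understood on $[0,\infty)$.

**Proposition 3.4.** *Let $\nu_N\to\nu$ vaguely, with $\nu[0,t)>0$ for all $t>0$, and assume (3.4). Let $X^N=X^N(\nu_N)$, and suppose that $1/x_1$ is tight. Then:*

(a) *$T(X^N)$, $1/I(X^N)$ and $M(X^N)$ are tight. So is $\Lambda_{b_N}(X^N)$ whenever $\int e^{-b_N}d\nu_N$ is bounded for large $N$.*

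(b) *The laws of $X^N$ are relatively compact on $\mathfrak X$.*

(c) *Let $X$ be a subsequential limit with infinitely many points almost surely. If $k=1$ or $\nu=x^\alpha dx$, then the conditional law of $(x_1,\dots,x_k)$ given $X_{>k}$ is $\gamma_k^\nu(X_{>k})$.*

*Proof.* (a) Let $Y=X^N\setminus1$ and $c=1-2^{-m}$. For $x>\varepsilon$,
$$
W_Y^+(x)\le W_Y^+(\varepsilon/2)\,e^{-cT(Y)x^m},\qquad I(Y)\ge W_Y^+(\varepsilon/2)\,\nu_N(0,\varepsilon/2].
$$
By (3.4), for large $N$,
$$
\mathbb P(x_1>\varepsilon\mid Y)\le C_\varepsilon\sup_{x>\varepsilon}e^{x^\kappa-cT(Y)x^m}.
$$
The right side tends to $0$ as $T(Y)\to\infty$. Since $1/x_1$ is tight, so is $T=T(X^N)$. Lemma 3.2(c) now gives the claims about $1/I$ and $\Lambda_{b_N}$.

The number $M=M(X^N)$ is finite. Apply (3.2) with $b=x^\kappa$ and $r=1$, and use (3.1). This gives
$$
M\le C\bigl(1+T+\log(2M\Lambda_b)\bigr),
$$
so $M$ is tight.

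(b) On $\{T\le A,\ M\le A\}$ we have $x_j^{-m}\le(A/j)^{m/\kappa}$ for $j>A$. This set is therefore relatively compact.

(c) Let $P_N\to P$ in $\mathfrak X$, with $P$ nonempty. The measures $W_{P_N}^+\nu_N$ converge weakly to $W_P^+\nu$ and are eventually supported in a fixed compact set. The normalizing constant of $\gamma_k^\nu(P)$ is positive, so $\gamma_k^{\nu_N}(P_N)\to\gamma_k^\nu(P)$. By Skorokhod's representation we can pass to the limit in
$$
\mathbb E\bigl[\varphi(x_1,\dots,x_k)\chi(X_{>k})\bigr]=\mathbb E\Bigl[\chi(X_{>k})\int\varphi\,d\gamma_k^{\nu_N}(X_{>k})\Bigr]
$$
for bounded continuous $\varphi$ and $\chi$. ∎

## 4. The limit process

Call a random element of $\mathfrak X$ a *Gibbs process* if it has infinitely many points and its conditional laws are $\gamma_k^\nu$, with $\nu=x^\alpha dx$, for all $k$. We say that $X$ has *density* $\ell$ if $n_X(r)/r^\rho\to\ell$ almost surely as $r\to\infty$. If $X$ is Gibbs with density $\ell$, then $X/\tau$ is Gibbs with density $\tau^\rho\ell$.

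**Proposition 4.1.** *In Proposition 3.4 let $\nu=x^\alpha dx$. Then every subsequential limit $X$ is either almost surely empty or a Gibbs process with a nonrandom density $\ell>0$.*

*Proof.* Passing to a subsequence and using Skorokhod's representation, we may assume that $X^N$, $M(X^N)$ and the variables $\Lambda'$ converge almost surely. Then $M(X)<\infty$.

We first work on the event that $X$ is nonempty. Inequality (3.3) passes to the limit and gives
$$
\int_0^rW_{X\setminus1}(x)\,x^\alpha dx=O\bigl((1+n_X(r))^2\bigr).\tag{4.1}
$$
For finite $X$ the left side would tend to infinity, so $X$ is infinite. By Jensen's inequality, (4.1) also gives $\int_r^{2r}U_X^+\frac{dx}x=O(\log r)$.

Let $b=C_0\log(1+x^\kappa)$ with $C_0\kappa>a$. Apply Lemma 3.2(c) to $e^{-b}$ times a compactly supported continuous cutoff. Let $N\to\infty$ using Fatou's lemma, and then remove the cutoff. Since $I(X)>0$, we find that $\Lambda_b(X)<\infty$ almost surely.

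Lemma 3.2(a),(b) now bounds the negative part of $U_X$. Together with the bound on $U_X^+$, this yields
$$
\int_r^\infty|U_X|\,x^{-\rho-1}dx=O(r^{-\rho}\log r).
$$
Hence $\Phi_X(r)=c_\psi\ell+O(r^{-\rho}\log r)$ for some random $\ell\ge0$. If $\ell=0$, then $\sum_j\psi(r/x_j)=O(\log r)$, which is impossible for infinite $X$. So $\ell>0$. By (3.1) and Lemma 3.1, $n_X(r)/r^\rho\to\ell$.

Put $\ell=0$ when $X$ is empty. It remains to show that $\ell$ is nonrandom.

Take $r$ with $\mathbb P(r\in X)=0$. By Proposition 2.2, Chebyshev's inequality and tightness, the means $\mathbb E\,n_{X^N}(r)$ are bounded. If $e(r)$ is a limit point of these means, Fatou's lemma gives
$$
\mathbb E\,(n_X(r)-e(r))^2\le e(r).
$$
Since $n_X(r)/r^\rho$ converges, this forces $e(r)=O(r^\rho)$. Therefore $(n_X(r)-e(r))/r^\rho\to0$ in $L^2$, and $\ell$ is constant. If $\ell>0$, then $X$ is Gibbs by Proposition 3.4(c). ∎

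**Proposition 4.2.** *Two Gibbs processes with the same density $\ell>0$ have the same law.*

*Proof.* Take $X$ and $X'$ independent, and let $c>1$. Both $x_j$ and $x_j'$ are asymptotic to $(j/\ell)^{1/\rho}$. So the event $E_k=\{X_{>k}\le cX'_{>k}\}$ has probability tending to $1$.

Let $\varphi$ be a bounded continuous increasing function of finitely many coordinates. Conditioning on $X_{>k}$ and $X'_{>k}$ and using Proposition 2.1(a), we get for large $k$
$$
\mathbb E\varphi(X)-\mathbb E\varphi(cX')\le2\|\varphi\|_\infty\,\mathbb P(E_k^c).
$$
Let $k\to\infty$ and then $c\downarrow1$. By symmetry, $\mathbb E\varphi(X)=\mathbb E\varphi(X')$. Such functions determine the law. ∎

**Theorem 4.3.** *Let the weights $\nu_N$ converge vaguely to $x^\alpha dx$ and satisfy (3.4). Suppose that their kernels satisfy $K_N(0,0)\to\tau^a\mathcal K(0,0)$ for some $\tau\in[0,\infty)$. Then*
$$
K_N(x,y)\to\tau^a\mathcal K(\tau x,\tau y),
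$$
*and $X^N(\nu_N)\to\mathcal B/\tau$ in law on $\mathfrak X$, the limit being empty if $\tau=0$. The process $\mathcal B$ is Gibbs and has a density $\ell_*>0$.*

*Proof.* By (2.3), $1/x_1$ is tight. So Propositions 3.4 and 4.1 apply. Consider a subsequence along which $X^N\to X$. We claim that along it
$$
K_N[z,w]\to\mathbb E\,\frac{\Pi_{X\setminus1}(z,w)}{I(X\setminus1)},\tag{4.2}
$$
where $I$ of the empty configuration is $\infty$.

Fix $R>0$ and put $G(Y)=\Pi_Y(-R,-R)/I(Y)\in(0,\infty]$, with $I$ computed from $\nu_N$. This is a decreasing function of $Y$. By (2.2), the measure $\Pi_Y(-R,-R)\pi(dY)$ is $K_N[-R,-R]$ times the law of $X^{N-1}\bigl((x+R)(x^\theta+R)\nu_N\bigr)$.

By Proposition 2.1(b), this law gives the set $\{G>A\}$ mass at most $\varepsilon_N(A)=\mathbb P(G(X^N)>A)$. The variables $G(X^N)$ are tight by Proposition 3.4(a). On the other hand,
$$
\int_{G\le A}\Pi_Y(-R,-R)\,\pi(dY)\le A\int I\,d\pi=A .
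$$
Hence $(1-\varepsilon_N(A))K_N[-R,-R]\le A$, and $K_N[-R,-R]$ is bounded. For $|z|,|w|\le R$ and $Y=X^N\setminus1$, it follows that
$$
\Bigl|K_N[z,w]-\mathbb E\Bigl[\frac{\Pi_Y(z,w)}{I(Y)};\ G(Y)\le A\Bigr]\Bigr|\le C\varepsilon_N(A).
$$
Let $N\to\infty$, and then let $A\to\infty$ through continuity points of the limit law of $G(Y)$. That law has finite mean by Fatou's lemma. This proves (4.2).

Apply this first to $\nu_N=x^\alpha\mathbf 1_{(0,N^{1/\rho})}dx$. By [B, (3.5) and the proof of Theorem 3.4], these kernels converge to $\mathcal K$ on $[0,\infty)^2$. Since $\mathcal K(0,0)>0$, a subsequential limit is nonempty. It is therefore a Gibbs process of some density $\ell_*>0$, and for it the right side of (4.2) equals $\mathcal K$. The correlation measures converge as well, and Hadamard's inequality shows that they determine the law. So this process is $\mathcal B$.

In general, by Proposition 4.2, every subsequential limit is $\mathcal B/\tau'$ for some $\tau'\ge0$. By scaling, the right side of (4.2) is then $\tau'^a\mathcal K(\tau'x,\tau'y)$. Its value at the origin forces $\tau'=\tau$. ∎

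**Remark 4.4.** In (3.4) one cannot replace $x^\kappa$ by $Ax^m$ with arbitrary $A$. Let $R=N^{1/m}$, and let $\nu_N$ be $x^\alpha\mathbf 1_{(0,R)}dx$ plus atoms of mass $e^{AN}$ at $R(2+i/N)$, $1\le i<N$.

Leaving $j$ atoms vacant multiplies the total weight of configurations by at most $e^{(C-A)Nj}$, both in the ensemble and in $\pi$. So for large $A$ all atoms are occupied with probability tending to $1$. Then $K_N(0,0)$ has a finite positive limit, but the limit process is a single point with density proportional to $x^\alpha e^{-cx^m}$.

## 5. Ensembles with a fixed weight

Fix a weight $\mu$ and put $F(s)=\mu(0,s]$. Recall that $F$ is *regularly varying at $0$ with index $a$* if $F>0$ and $F(\lambda s)/F(s)\to\lambda^a$ as $s\to0$, for every $\lambda>0$. Convergence of processes now means convergence in law as point processes on $[0,\infty)$.

**Lemma 5.1.** *Let $0\le p\le1+\theta$. If $X^N(\mu)/s_N$ and $X^{N-1}(x^p\mu)/s_N'$ converge to processes $\xi,\xi'$ in $\mathfrak X$ with the same positive density, then $s_N'/s_N\to1$.*

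*Proof.* Let $c\in[0,\infty]$ be a limit point of $s_N'/s_N$. By Proposition 2.1(b),(c), we have $\xi_k\preceq c\,\xi_k'\preceq\xi_{k+1}$. Divide by $k^{1/\rho}$ and let $k\to\infty$. ∎

**Theorem 5.2.** *For every $\theta>0$, $\alpha>-1$ and every weight $\mu$, the following are equivalent:*

(i) *$F$ is regularly varying at $0$ with index $a=\alpha+1$, and $K_N(0,0)\to\infty$;*

(ii) *there are $s_N\to0$ such that $X^N(\mu)/s_N\to\mathcal B^{(\alpha,\theta)}$.*

*In this case*
$$
F(s_N)K_N(0,0)\to\frac1{\Gamma(1+a)\Gamma(1+a/\theta)},\qquad aF(s_N)K_N(s_Nx,s_Ny)\to\mathcal K^{(\alpha,\theta)}(x,y).\tag{5.1}
$$

*Moreover, suppose that $s_N\to0$, $s_{N+1}/s_N\to1$, and $X^N(\mu)/s_N$ converges to a simple point process $\xi$ which almost surely has infinitely many points and none at $0$. Then* (i) *holds for some $\alpha$, and $\xi$ is a dilation of $\mathcal B^{(\alpha,\theta)}$.*

*Proof.* Assume (i). By regular variation we can choose $s_N\to0$ satisfying the first relation in (5.1). Its right side is $\mathcal K(0,0)/a$.

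The weights $\nu_N=\mu(s_N\,\cdot)/(aF(s_N))$ converge vaguely to $x^\alpha dx$. Their kernels are $aF(s_N)K_N(s_Nx,s_Ny)$. Since $F$ is bounded, $F(2s)\le CF(s)$ for all $s$. Thus $\nu_N(0,t]\le Ct^C$ for $t\ge1$, and (3.4) holds. Theorem 4.3 with $\tau=1$ gives (ii) and (5.1). Considering the law of the first point shows that any other sequence as in (ii) is asymptotic to this one.

Next we prove the last assertion. Since $x_1\to0$ in probability, (2.3) gives $F>0$ and $K_N(0,0)\to\infty$. By Lemma 8.1 in the appendix, $F(2s)\le CF(s)$ for all $s$. Consequently the weights $\nu_N=\mu(s_N\,\cdot)/F(s_N)$ satisfy (3.4) and are vaguely relatively compact, and every limit point $\nu$ charges each interval $[0,t)$.

By Proposition 3.4(c), the conditional law of $\xi_1$ given the other points is proportional to $W^+_{\xi\setminus1}\nu$. This holds for every limit point $\nu$, while the law of $\xi$ is fixed. Choose $t_1>0$ with $\mathbb P(\xi_2>t_1)>0$. Then all limit points are proportional on $[0,t_1]$, and none has an atom at $0$.

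Fix a limit point $\nu$ and $t_0\in(0,t_1)$ with $\nu\{t_0\}=0$. For all but countably many $\lambda\in(0,1)$,
$$
\frac{F(\lambda s)}{F(s)}\to\frac{\nu[0,\lambda t_0]}{\nu[0,t_0]}>0
$$
along any sequence $s\sim t_0s_N$. Because $s_{N+1}/s_N\to1$, the same holds as $s\to0$. By Karamata's characterization theorem [BGT, Theorem 1.4.1], a positive limit for a set of $\lambda$ of positive measure implies regular variation. The index is positive because $\nu\{0\}=0$. So (i) holds, and by the first part $\xi$ is a dilation of the corresponding process $\mathcal B$.

Finally assume (ii). Lemma 5.1 with $p=0$ gives $s_{N+1}/s_N\to1$. By the assertion just proved, (i) holds with some $\alpha'$, and $\mathcal B^{(\alpha,\theta)}$ is a dilation of $\mathcal B^{(\alpha',\theta)}$. The mean number of points of $\mathcal B^{(\alpha,\theta)}$ in $(0,t]$ has order $t^{\alpha+1}$ as $t\to0$, so $\alpha'=\alpha$. ∎

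**Proposition 5.3.** *If $F>0$ and $\int e^{\varepsilon x^\rho}d\mu<\infty$ for some $\varepsilon>0$, then $K_N(0,0)\to\infty$.*

*Proof.* Suppose that $K_N(0,0)$ is bounded along a subsequence. By (2.3), Proposition 3.4 applies along it with $\nu_N=\mu$. So $T$, $M$ and $\Lambda_b$ are tight, where $b=-\varepsilon x^\rho$. If $x_N>1$, then (3.1) and Lemma 3.2(a),(b) give
$$
0<\Phi_{X^N}(x_N)\le CT-\varepsilon\log x_N+C\log(2M\Lambda_b).
$$
Hence $x_N$ is tight. This contradicts $N\le Tx_N^m$. ∎

**Example 5.4.** For compactly supported $\mu$, regular variation alone is necessary and sufficient. Thus the pure point weight $\sum_{j\ge1}j^{-\alpha-2}\delta_{1/j}$ has the limit $\mathcal B^{(\alpha,\theta)}$. So does $x^\alpha\log^\beta(2/x)\,dx$ on $(0,1)$ for every real $\beta$. Among weights of unbounded support, the results cover $x^\alpha e^{-x^p}dx$ for all $p\ge\rho$.

## 6. Ensembles with a varying weight

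We now express the scale through the global distribution of points. Consider weights $\mu_N=e^{-NV}\mu$ under the following assumptions.

1. Near $0$, $d\mu=x^\alpha h(x)dx$ with $h(0+)=1$. At infinity, $\mu(0,x]$ grows at most polynomially.
2. $V$ is a Borel function bounded below, and $V(x)=O(x^\kappa)$ as $x\to0$ for some $\kappa>\rho$.
3. The empirical measures of $X^N(\mu_N)$ converge weakly in probability to a nonrandom probability measure $\sigma$ on $[0,\infty)$.

**Theorem 6.1.** *Under these assumptions, the limit $c=\lim_{x\to0}x^{-\rho}\sigma[0,x]$ exists and is finite. With $\ell_\theta$ as in (1.1) and $\tau=(c/\ell_\theta)^{1/\rho}$,*
$$
N^{-a/\rho}K_N\bigl(xN^{-1/\rho},yN^{-1/\rho}\bigr)\to\tau^a\mathcal K^{(\alpha,\theta)}(\tau x,\tau y).
$$
*Furthermore, $\ell_*=\ell_\theta$ for every $\alpha$.*

*Proof.* We may take $\kappa<m$. Set
$$
t_N=\min\bigl(N^{-1/\rho},K_N(0,0)^{-1/a}\bigr),\qquad \nu_N=t_N^{-a}\mu_N(t_N\,\cdot),\qquad\varepsilon_N=Nt_N^\kappa\to0 .
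$$
There is $\delta_0>0$ such that on $(0,2\delta_0/t_N)$ the density of $\nu_N$ lies between $C^{-1}x^\alpha e^{-C\varepsilon_Nx^\kappa}$ and $Cx^\alpha e^{C\varepsilon_Nx^\kappa}$. Also $\nu_N\to x^\alpha dx$ vaguely.

We have $V(x)\ge-C_1x^\kappa$ everywhere. So $\int e^{-b_N}d\nu_N$ is bounded for
$$
b_N=C_0\log(1+x^\kappa)+C_1\varepsilon_Nx^\kappa
$$
with $C_0$ large. In particular (3.4) holds.

From any subsequence extract a further one along which
$$
Nt_N^\rho\to u\in[0,1],\qquad t_N^aK_N(0,0)\to\tau_0^a\,\mathcal K(0,0).
$$
By the choice of $t_N$, either $u=1$ or $\tau_0>0$. By Theorem 4.3, $X^N=X^N(\nu_N)$ converges to a process $X$ of density $\ell_*\tau_0^\rho$.

For $1\le r\le\delta_0/t_N$, Lemma 3.3, the density bounds and Jensen's inequality give
$$
\int_r^{2r}U_{X^N}^+\frac{dx}x\le C\log\bigl(2M\Lambda'(1+T)r\bigr)+C\varepsilon_Nr^\kappa .
$$
Summing over dyadic intervals bounds the increments of $\Phi_{X^N}$ from below. Inequality (3.2) with $b=b_N$ bounds them from above. Thus, for $\delta\le\delta_0$ and $1\le r\le R\le\delta/t_N$,
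$$
|\Phi_{X^N}(R)-\Phi_{X^N}(r)|\le\Gamma_N\,r^{-\rho}\log2r+CNt_N^\rho\,\delta^{\kappa-\rho}.\tag{6.1}
$$
Here $\Gamma_N$ is tight, and neither $\Gamma_N$ nor $C$ depends on $r$, $R$ or $\delta$.

The measures $\sigma_N=t_N^\rho\sum_j\delta_{t_Nx_j}$ converge to $u\sigma$ in probability, and $\Phi_{X^N}(\delta/t_N)=\Phi_{\sigma_N}(\delta)$. Combine (6.1) for $r=1$ with (3.1) and the bound $n_{X^N}(r)\le Tr^m$. This gives $\sigma_N[0,x]\le\Gamma_N'x^\rho$ for all $x\le\delta_0$, with $\Gamma_N'$ tight.

It follows that $u\sigma[0,x]\le Cx^\rho$. The same bound controls the logarithmic singularity of $\psi(\delta/x)$ at $x=0$, so $\Phi_{\sigma_N}(\delta)\to\Phi_{u\sigma}(\delta)$ in probability. In (6.1) take $R=\delta/t_N$, let $N\to\infty$, and then let $r\to\infty$. We obtain
$$
|\Phi_{u\sigma}(\delta)-c_\psi\ell_*\tau_0^\rho|\le Cu\,\delta^{\kappa-\rho}.
$$
If $u=0$, this forces $\tau_0=0$, which is excluded. So $u>0$, and Lemma 3.1 shows that $c$ exists and equals $\ell_*\tau_0^\rho/u$.

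Since $t_N\sim(u/N)^{1/\rho}$, Theorem 4.3 gives the asserted convergence with $\tau=\tau_0u^{-1/\rho}=(c/\ell_*)^{1/\rho}$. This value does not depend on the subsequence.

To compute $\ell_*$, take $\mu=x^\alpha dx$ and $V(x)=x$. By [B, (4.4)], $K_N(0,0)\sim N^{a/\rho}\mathcal K(0,0)$. Thus $\tau=1$ and $\ell_*=c$. By [FW, Proposition 1.3], $\sigma$ is the image of the Fuss–Catalan law under $t\mapsto\theta t^{1/\theta}$, that is,
$$
\int x^s\,d\sigma=\frac{\theta^s\,\Gamma(1+s/\rho)}{\Gamma(1+s/\theta)\,\Gamma(2+s)} .
$$
The residue at $s=-\rho$ equals $\rho c$. Hence $c=\theta^{-\rho}/(\Gamma(\rho)\Gamma(2-\rho))=\ell_\theta$. ∎

Finer information on the counting function of $\mathcal B$ is given in [CC].

**Corollary 6.2.** *Let $V$ be continuous on $[0,\infty)$, normalized by $V(0)=0$. Suppose that $V(x)/\log x\to\infty$ at infinity and that $V(x)=O(x^\kappa)$ at $0$ for some $\kappa>\theta/(1+\theta)$. Then the conclusion of Theorem 6.1 holds for the weights $x^\alpha e^{-NV(x)}dx$, with $\sigma$ the equilibrium measure.*

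*Proof.* By [Bu, Theorem 1.2 and Corollary 1.4], for continuous $V$ of this growth the empirical measures converge to the unique minimizer of
$$
-\frac12\iint\log\bigl|(x-y)(x^\theta-y^\theta)\bigr|\,d\sigma\,d\sigma+\int V\,d\sigma
$$
among probability measures. So assumption 3 holds. ∎

The support of $\sigma$ may have any number of components. If $c=0$, the theorem says that no points remain on the scale $N^{-1-1/\theta}$.

## 7. Ensembles of Hermite type

In this section $x^\theta$ means $\operatorname{sign}(x)|x|^\theta$, and $x^{\theta l}=(x^\theta)^l$. The ensemble and its kernel are defined as before, for an even measure $\mu$ on $\mathbb R\setminus\{0\}$ with finite moments.

**Theorem 7.1.** *Suppose that $F(s)=\mu[-s,s]$ is regularly varying at $0$ with index $a=\alpha+1$, and that $K_N(0,0)\to\infty$. Then there are $s_N\to0$ such that, locally uniformly on $\mathbb R^2$,*
$$
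\tfrac a2F(s_N)K_N(s_Nx,s_Ny)\to\mathcal K^{(\frac{\alpha-1}2,\theta)}(x^2,y^2)+xy^\theta\,\mathcal K^{(\frac{\alpha+\theta}2,\theta)}(x^2,y^2).
$$

The limit is the Hermite kernel of [B], with both terms written as series in $x$ and $y^\theta$.

*Proof.* As in [B, Section 5], we separate even and odd powers. Let $\mu_0$ be the image of $\mu$ under $x\mapsto x^2$, and let $\mu_1=t^{(1+\theta)/2}\mu_0$. The moments $g_{lk}$ vanish for odd $k+l$, so
$$
K_N(x,y)=K^{\mu_0}_{\lceil N/2\rceil}(x^2,y^2)+xy^\theta K^{\mu_1}_{\lfloor N/2\rfloor}(x^2,y^2).
$$
The distribution functions of $\mu_0$ and $\mu_1$ vary regularly with indices $a_0=a/2$ and $a_1=(a+1+\theta)/2$. Moreover $a_1\mu_1(0,s^2]\sim a_0s^{1+\theta}F(s)$.

Theorem 5.2 applies to $\mu_0$, with some scales $u_n$. By Proposition 2.1(c), the first point of $X^n(\mu_1)$ tends to $0$. By (2.3), Theorem 5.2 then applies to $\mu_1$ as well, with some scales $u_n'$.

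Both limits have density $\ell_\theta$, so Lemma 5.1 gives $u_{n-1}'\sim u_n\sim u_{n-1}$. Take $s_N^2=u_{\lceil N/2\rceil}$ and apply (5.1) to each term. ∎

Weights on $\mathbb R$ that are not even are not covered by this argument.

## 8. Appendix

**Lemma 8.1.** *Under the hypotheses of the last assertion of Theorem 5.2, $F(2s)\le CF(s)$ for all $s>0$.*

*Proof.* Choose $0<u_0<u_1<u<v<v_1$ such that the event $\{u_0<\xi_1<u_1,\ \xi_2>v_1\}$ has positive probability. Fix $\lambda\in(1,v/u)$.

Since $\xi_k\to\infty$, there are arbitrarily large $H$, each with some $k\ge2$, for which the probability remains positive after adding the condition $H<\xi_k<2H$. Fix such $H$ and $k$, with $H$ so large that $\eta=(v/H)^m$ satisfies
$$
\eta\le\tfrac12,\qquad 2\eta\,\lceil\log_\lambda(2H/u)\rceil\le\tfrac12 .
$$
Write $s=s_N$, and let $E_N$ be the corresponding event for $X/s$, where $X=X^N(\mu)$. The conditions are open, so $\liminf\mathbb P(E_N)>0$.

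Put $J=(us,vs]$, $A_1=(0,us]$ and $A_k=(0,2Hs]$. On $E_N$ we have $x_j\in A_j$ for $j=1,k$, and
$$
\int_JW_{X\setminus1}\,d\mu\le I_1(X\setminus1),\qquad\int_JW_{X\setminus k}\,d\mu\le I_2(X\setminus k).
$$
Hence (2.1) gives
$$
\mathbb E\Bigl[\mathbf 1_{E_N}\frac{\int_JW_{X\setminus j}\,d\mu}{W_{X\setminus j}(x_j)}\Bigr]\le\mu(A_j),\qquad j=1,k.
$$
By Markov's inequality, for each large $N$ there is a configuration in $E_N$ for which the two ratios are at most $C\mu(A_1)$ and $C\mu(A_k)$. Fix it.

The function $f=-\log W_{X_{>k}}$ is increasing and convex in $x^m$ on $[0,x_{k+1})$, and $f(0)=0$. So $f(vs)\le\eta f(Hs)$. The factors of $W_{X\setminus j}$ that come from the first $k$ points are bounded below on $J$ and bounded above at $x_j$, uniformly in $N$. Therefore
$$
\mu(J)e^{-f(vs)}\le CF(us),\qquad\mu(J)e^{-f(vs)}\le CF(2Hs)e^{-f(Hs)}.
$$

Suppose that $F(vs)\ge2F(us)$, so that $\mu(J)\ge F(vs)/2$. The second inequality gives $f(Hs)\le C+2\log\bigl(F(2Hs)/F(vs)\bigr)$. The first then gives
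$$
\log\frac{F(vs)}{F(us)}\le C+2\eta\log\frac{F(2Hs)}{F(vs)}.\tag{8.1}
$$
If $F(vs)<2F(us)$, then (8.1) holds trivially.

Since $s_{N+1}/s_N\to1$, every small $t$ satisfies $us_N\le t<\lambda t\le vs_N$ for some large $N$. Put $d(t)=\log\bigl(F(\lambda t)/F(t)\bigr)$. For small $t$, inequality (8.1) and the choice of $H$ yield
$$
d(t)\le C+2\eta\log\frac{F(2Ht/u)}{F(t)}\le C+\tfrac12\sup_{t'\ge t}d(t').
$$
The supremum is finite for each $t>0$, because $F$ is positive, nondecreasing and bounded. It follows that $d$ is bounded on $(0,\infty)$, which proves the lemma. ∎
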